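# Virasoro constraints and Boolean percolation on the Brownian plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Remove from the Brownian plane a unit ball around each point of a Poisson process. We compute the probability that the root lies in an unbounded component of the remaining set. It is the square root of a solution of a Lamé equation, and its first zero gives the critical intensity $\rho_c=2.111\ldots$ exactly. We also solve the model on the uniform infinite planar triangulation, for every radius. The proof uses the Virasoro constraints of the vacant cluster to move a contour integral from the boundary point of a spectral curve to its critical points.

## 0. Introduction

In the Boolean model of Gilbert [Gil61], a unit ball is placed at each point of a Poisson process. In the Euclidean plane, the intensity at which the uncovered set stops percolating has never been determined exactly; see [MR96] for the general theory. This paper determines it in random planar geometry, together with the whole percolation probability.

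Exact results on random planar maps began with Angel's proof that site percolation on the uniform infinite planar triangulation (UIPT) has threshold $1/2$ [Ang03]. Thresholds for other Bernoulli models followed [AC15, BC22], as did the law of the clusters [BCM19]. Ménard computed the percolation probability for site percolation [Men23], and Albenque and Ménard treated Ising clusters [AM22].

In all these models a site interacts at most with its neighbours. Balls of radius $r$ instead couple sites at distance $2r$, through the random metric itself. To our knowledge the threshold was unknown for every $r\ge1$, and also for the Brownian plane.

One step of our proof parallels an idea of Guo and Zhang [GZ25]. They write the Virasoro constraints of topological recursion as residues at the critical points of the spectral curve. The residue formula then carries the constraints to the boundary points, where enumerative invariants are read off. We apply a similar transfer, in the opposite direction, to the linearized constraints of a percolation cluster.

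### 0.1. The Boolean model

Let $\mathbb T$ be the UIPT, with loops and multiple edges allowed. It is the local limit of uniform rooted triangulations of the sphere [AS03, Ste18].

Fix an integer $r\ge0$ and $p\in[0,1)$. Declare each vertex a *centre* independently with probability $p$. A vertex is *covered* if it is within graph distance $r$ of a centre, and *vacant* otherwise. Let $C$ be the vacant cluster of the root vertex, which is empty if that vertex is covered. Write $|C|$ for its number of vertices and set
$$\theta_r(p)=\mathbb P(|C|=\infty).$$
All probabilities average over both the surface and the centres.

Let $(\mathcal P,D,\mu,o)$ be the Brownian plane [CLG14], with metric $D$, volume $\mu$ and root $o$. We normalize it as the limit of $\mathbb T$ with distances divided by $r$ and mass $1/(3r^4)$ at each vertex. Given $\mathcal P$, let $\Pi$ be a Poisson process of intensity $\rho\mu$. The *vacant set* is $\{x:D(x,\Pi)>1\}$. Let $\theta(\rho)$ be the probability that $o$ lies in an unbounded component of it.

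### 0.2. Percolation on the Brownian plane

Let $\operatorname{sl}$ be the lemniscatic sine, defined by $\operatorname{sl}''=-2\operatorname{sl}^3$, $\operatorname{sl}(0)=0$, $\operatorname{sl}'(0)=1$. Put
$$J(s)=1-\tfrac32\operatorname{sl}(s)^4+\tfrac32\operatorname{sl}(s)\operatorname{sl}'(s)\int_0^s\operatorname{sl}(u)^2\,du .$$
Differentiation shows that
$$J''+12\operatorname{sl}^2J=0,\qquad J(0)=1,\quad J'(0)=0. \tag{0.1}$$
At the first maximum of $\operatorname{sl}$ we have $J=-1/2$. So $J$ has a first positive zero $s_c$, and numerically $s_c\approx1.0892$.

**Theorem 1.** *Let $\rho_c=\frac32s_c^4\approx2.111$. For $0\le\rho<\rho_c$,*
$$\theta(\rho)=\sqrt{J\big((2\rho/3)^{1/4}\big)} .$$
*For $\rho\ge\rho_c$, the vacant set almost surely has no unbounded component.*

The zero $s_c$ is simple by (0.1). Hence $\theta(\rho)$ vanishes like $(\rho_c-\rho)^{1/2}$.

### 0.3. Percolation on the UIPT

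Put $L=r+1$. Define rational functions of $z$ by $u_L=z-1+z^{-1}$, $w_{L+1}=2z^{-1}-z^{-2}$ and
$$w_\ell=3-u_\ell^2-w_{\ell+1},\qquad u_{\ell-1}=\frac{2(1-p)}{w_\ell}-u_\ell,\qquad \ell=L,\dots,1. \tag{0.2}$$
Let $J_r(p)=\lim_{z\to1}du_0/du_L$. This is a rational function of $p$.

Let $u_+=u_0(1)$. Let $z$ increase from $1$ along the real projective line, and let $u_-$ be the value of $u_0$ at the next critical point of $u_0:\mathbb P^1\to\mathbb P^1$.

**Theorem 2.** *The function $J_r$ has a smallest positive zero $p_r$, and*
$$\theta_r(p)=\tfrac12\sqrt{J_r(p)\,(u_+-u_-)}\ \ \text{ for }p<p_r,\qquad \theta_r(p)=0\ \ \text{ for }p\ge p_r .$$
*Moreover $r^4p_r\to\rho_c/3$ as $r\to\infty$.*

**Remark 0.1.** Both theorems concern the vacant set. We expect the covered set to percolate exactly above the same thresholds, but we do not prove this. We make no claim about the Euclidean model.

**Remark 0.2.** Several ingredients are borrowed.

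- Viewing a cluster as a Boltzmann map comes from [BBG12, BCM19].
- Computing the probability of a finite cluster by varying the face weights comes from [AM22, Men23].
- Label-dependent weights on trees appear in [BDG03], and the continuum equation for labels in [Del03].

The new steps are the spectral curve of the vacant cluster for $r\ge1$, the evaluation of $\theta_r$ as one residue, and estimates uniform in $r$.

### 0.4. Outline of the paper

In §1 we show that the vacant cluster satisfies Virasoro constraints. In §2 we compute its spectral curve. In §3 we apply the residue formula and prove Theorem 2. In §4 we prove Theorem 1, and §5 gives examples.

## 1. The vacant cluster as a Boltzmann map

In this section we recall the Virasoro constraints for planar maps, specialize to triangulations, and decompose a configuration along its vacant cluster.

### 1.1. Virasoro constraints for planar maps

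A *map with boundary* is a planar map rooted at a corner. The face containing that corner is the outer face, and its degree is the *perimeter*. The boundary need not be simple. The map consisting of one vertex has perimeter $0$.

Give weight $t>0$ to each vertex and $q_k\ge0$ to each inner face of degree $k$. Let $W_\ell$ be the total weight of maps of perimeter $\ell$, and put
$$W(x)=\sum_{\ell\ge0}W_\ell\,x^{-\ell-1},\qquad V'(x)=x-\sum_{k\ge1}q_kx^{k-1},\qquad y=W-\tfrac12V' .$$
Removing the root edge gives Tutte's equations, which are the genus-zero Virasoro constraints. On an annulus where both series converge, they read
$$\oint x^{m+1}y^2\,dx=0,\qquad m\ge-1. \tag{1.1}$$
Equivalently, $y^2$ extends holomorphically to the disc enclosed by the annulus.

We use the following known facts. For the first see [BG12] and [Eyn16, Chapter 3]. The second is the one-cut lemma of [BBG12].

**Proposition 1.1.** *Suppose that $q_3>0$ and that all $W_\ell$ and $\partial_tW_\ell$ are finite. There are universal power series $R,S$ in $t$ and the $q_k$, with nonnegative coefficients and with finite positive values, such that the following holds. Put*
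$$a=S-2\sqrt R,\qquad b=S+2\sqrt R,\qquad \sigma(x)=\sqrt{(x-a)(x-b)}\sim x .$$

1. *We have $\partial_tW=1/\sigma$ and*
$$\frac{\partial W_1}{\partial q_k}=-\frac1{4\pi i}\oint x^{k-1}\sigma\,dx=\frac Rk\,[z^1]\Big(z+S+\frac Rz\Big)^k. \tag{1.2}$$
2. *The series $W$ converges for $|x|>b$, diverges for $|x|<b$, and extends holomorphically to $\mathbb C\setminus[a,b]$. The series $V'$ converges for $|x|<b$, and $W(x+i0)+W(x-i0)=V'(x)$ for $a<x<b$.*

The spectral curve thus has critical points over $a$ and $b$, and the $W_\ell$ are read at the boundary point $x=\infty$. Note that $|a|<b$.

### 1.2. Triangulations

Take $t=\tau$, $q_3=1$ and all other $q_k=0$. In this case write $T(\xi)=\sum T_\ell\,\xi^{-\ell-1}$ for $W$, and mark $R,S,a,b$ with the subscript $\triangle$. Then $S_\triangle=S_\triangle^2+2R_\triangle$ and $\tau=R_\triangle(1-2S_\triangle)$. For $|z|>1$,
$$\xi=S_\triangle+\sqrt{R_\triangle}\,(z+z^{-1}),\qquad T=(1-2S_\triangle)\sqrt{R_\triangle}\,z^{-1}-R_\triangle z^{-2}. \tag{1.3}$$
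The critical weight is $\tau_c=1/(12\sqrt3)$. At $\tau_c$ we have $R_\triangle=1/12$, and the cut has endpoints
$$a_c=\tfrac12-\tfrac{3}{2\sqrt3},\qquad b_c=\tfrac12+\tfrac1{2\sqrt3}.$$

Put $\varepsilon=\sqrt{1-\tau/\tau_c}$ and $\kappa=\partial_\tau^2(\varepsilon^3)$, so that $\kappa\to+\infty$ as $\tau\uparrow\tau_c$. For a function $f$ of $\tau$, define
$$\delta f=\lim_{\tau\uparrow\tau_c}\kappa^{-1}\partial_\tau^2f .$$
If $f$ is holomorphic in $\varepsilon$ and has no linear term, then $\partial_\tau f$ is bounded and $\delta f$ is the coefficient of $\varepsilon^3$.

The functions $S_\triangle$ and $2\sqrt{R_\triangle}$ are holomorphic in $\varepsilon$ and have the same negative linear term. So $b_\triangle$ has a linear term and $a_\triangle$ has none. Integrate $\partial_\tau T=((\xi-a_\triangle)(\xi-b_\triangle))^{-1/2}$ at fixed $\xi\ne a_c,b_c$. This shows that, on either sheet, $T$ has no linear term in $\varepsilon$ and
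$$\delta T(\xi)=\delta T_1\,(\xi-b_c)^{-3/2}(\xi-a_c)^{-1/2},\qquad \delta T_1>0. \tag{1.4}$$

Given a rooted triangulation of the sphere, split its root edge into two and insert a loop between them at the root vertex. This is a bijection onto triangulations of perimeter $1$ with at least three vertices. It preserves vertices and distances, and we use it without further mention.

### 1.3. The cluster decomposition

Give a triangulation with boundary and $n$ vertices the weight $\tau^n$, and choose centres as in §0.1. From now on, $W_\ell$ is the total weight of configurations of perimeter $\ell$ whose boundary vertices are all vacant. Let $C$ be the map formed by the vacant cluster of the boundary and all edges between its vertices.

**Lemma 1.2.** *Put $t=(1-p)\tau$. There are power series $q_k(\tau)$ with nonnegative coefficients and $q_3\ge1$ such that the event $\{C=\mathfrak c\}$ has weight*
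$$t^{|\mathfrak c|}\prod_{f}q_{\deg f}(\tau).$$
*The product is over the inner faces of $\mathfrak c$.*

*Proof.* Cut along $C$. Each inner face is filled by a triangulation with simple boundary, in which no inner edge joins two boundary vertices.

The vertices of $\mathfrak c$ are all vacant if and only if none of them is a centre and no filling has a centre within distance $r$ of its boundary. In that case a path of length at most $r$ from a centre never meets $\mathfrak c$. So whether a vertex is covered is decided inside its own filling.

The map $\mathfrak c$ is then the whole cluster if and only if, in each filling, every inner vertex adjacent to the boundary is covered. Let $q_k$ be the weight of the fillings of a $k$-gon that satisfy these conditions, counting inner vertices only. The bare triangle gives $q_3\ge1$. ∎

For $\tau\le\tau_c$ we have $W_\ell\le T_\ell$ and $t\,\partial_tW_\ell\le\tau\,\partial_\tau T_\ell<\infty$, where $\partial_t$ is taken at fixed $q_k$. Hence §1.1 applies to the weights $t,q_k(\tau)$. The symbols $R,S,a,b,\sigma,V',y$ now refer to these weights, at $\tau=\tau_c$ unless another value is indicated.

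## 2. The spectral curve of the vacant cluster

In this section we obtain the curve $(x,W)$ from (1.3) by an area-preserving birational map. We then study it near the critical point over $b$, uniformly in $r$.

### 2.1. A recursion on the distance to the boundary

**Lemma 2.1.** *For $x>0$ we have $W(x)=A_1$, where $(A_\ell,B_\ell)_{1\le\ell\le L}$ is the least nonnegative solution of*
$$A_1=\frac t{x-B_1},\qquad A_\ell=\frac t{1-B_\ell-B_{\ell-1}}\quad(2\le\ell\le L),\qquad B_\ell=B_\ell^2+A_\ell+A_{\ell+1}\quad(1\le\ell\le L). \tag{2.1}$$
*Here $A_{L+1}=T(1-B_L)$, and all right-hand sides are read as power series with nonnegative coefficients.*

*Proof.* The boundary is vacant exactly when no vertex within distance $r$ of it is a centre. So $W$ counts triangulations with weight $t$ for these vertices and weight $\tau$ for the others.

Add a vertex $v_*$ in the outer face and join it to every outer corner. For positive perimeter, this is a bijection onto triangulations of the sphere that are rooted at $v_*$ and have no loop at $v_*$. The degree of $v_*$ is the perimeter. The vertices of weight $t$ are those at distance $1,\dots,L$ from $v_*$.

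Apply the bijection of [BDG04] between pointed maps and labelled mobiles. It has three properties that we use:

- vertices at distance $\ell\ge1$ from $v_*$ become vertices labelled $\ell$;
- edges from distance $\ell$ to distance $\ell-1$ become corners labelled $\ell$;
- edges between two vertices at distance $\ell$ become edges flagged $\ell$.

Let $A_\ell$ count mobiles planted at a corner labelled $\ell$, and let $B_\ell$ count half-mobiles planted at a flag $\ell$. For triangles, with weight $t_\ell$ at label $\ell$, the recursive decomposition of mobiles is
$$A_\ell=\frac{t_\ell}{1-B_\ell-B_{\ell-1}},\qquad B_\ell=B_\ell^2+A_\ell+A_{\ell+1}.$$
Excluding loops at $v_*$ sets $B_0=0$. A weight $1/x$ for each corner labelled $1$ changes the first equation to $A_1=t_1/(x-B_1)$. The planted corner is counted twice, so $A_1=\sum W_\ell\,x^{-\ell-1}$.

The equations with $\ell>L$ form the same system with constant weight $\tau$ and with $1-B_L$ in place of $x$. Therefore $A_{L+1}=T(1-B_L)$. ∎

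Set $x_0=x$ and $x_\ell=1-B_\ell$, and write
$$x_\ell=\frac12+\frac{u_\ell}{2\sqrt3},\qquad A_\ell=\frac{w_\ell}{12}.$$
Then (2.1) becomes
$$w_\ell=3-u_\ell^2-w_{\ell+1},\qquad u_{\ell-1}=\frac{2t/\tau_c}{w_\ell}-u_\ell. \tag{2.2}$$
Each of these $2L$ substitutions is an involution with Jacobian $-1$. So
$$F:(x_L,A_{L+1})\longmapsto(x_0,A_1)$$
is birational, has Jacobian $1$, and depends on $\varepsilon$ only through $\varepsilon^2$.

Substitute (1.3) for $(x_L,A_{L+1})$ and call the image $(X(z,\varepsilon),Y(z,\varepsilon))$. At $\varepsilon=0$ this is the recursion (0.2). Since $z$ is a rational function of $(\xi,T)$, it is also a rational function of $(X,Y)$.

At $\varepsilon=0$ put $J^{(\ell)}=\lim_{z\to1}du_\ell/du_L$, so that $J^{(L)}=1$ and $J^{(0)}=J_r(p)$. Call the pair $(r,p)$ *regular* if
$$w_\ell(1)>0\quad(1\le\ell\le L),\qquad J^{(\ell)}>0\quad(0\le\ell\le L).$$

### 2.2. Large radius

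Define $w_0$ by the first equation of (2.2). Introduce rescaled variables
$$h=\frac1L,\quad z=1+h\zeta,\quad \varepsilon=h^2\hat\varepsilon,\quad u_\ell=1+h^2U_\ell,\quad \tfrac12(w_{\ell+1}-w_\ell)=h^3P_\ell .$$
In these variables,
$$X=b_c+\frac{h^2U_0}{2\sqrt3},\qquad Y=\frac{X-X^2}2+\frac{h^3P_0}{12}. \tag{2.3}$$

**Lemma 2.2.** *Let $L\to\infty$ with $2L^4p\to s^4$, where $s\ge0$. Then the $U_\ell$ and $P_\ell$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $(\zeta,\hat\varepsilon)=(0,0)$. Moreover,*
$$\max_{0\le\ell\le L}\big|J^{(\ell)}-J\big(s(1-\ell/L)\big)\big|\longrightarrow0 .$$
*In particular $J_r(p)\to J(s)$. If $s<s_c$, then $(r,p)$ is regular for large $L$.*

*Proof.* By (1.3),
$$\xi=b_\triangle+\sqrt{R_\triangle}\,\frac{(z-1)^2}z,\qquad T-\frac{\xi-\xi^2}2=\frac{z-z^{-1}}2\Big(R_\triangle(z+z^{-1})-(1-2S_\triangle)\sqrt{R_\triangle}\Big).$$
The last bracket is $O(|z-1|^2+|\varepsilon|)$. So $(U_L,P_L)$ converges locally uniformly to a polynomial in $(\zeta,\hat\varepsilon)$. At $\hat\varepsilon=0$ the limit is $(\zeta^2,\zeta^3)$.

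We have $w_\ell=1-h^2U_\ell-h^3P_\ell-\frac12h^4U_\ell^2$. Put $\beta=L^4p+\hat\varepsilon^2$, so that $t/\tau_c=1-h^4\beta+O(h^8)$. On bounded sets, expanding (2.2) gives
$$U_{\ell-1}=U_\ell+2hP_\ell+O(h^2),\qquad P_{\ell-1}=P_\ell+h(3U_\ell^2-2\beta)+O(h^2).$$
This is an Euler scheme, in the time $\lambda=1-\ell/L$, for the system $\dot U=2P$, $\dot P=3U^2-s^4-2\hat\varepsilon^2$.

At $\zeta=\hat\varepsilon=0$ the solution is $U=-s^2\operatorname{sl}(s\lambda)^2$, which is bounded. By Gronwall's inequality the scheme converges uniformly for $\lambda\in[0,1]$ and for complex $(\zeta,\hat\varepsilon)$ near $0$. Derivatives converge by Cauchy's formula.

Finally, $J^{(\ell)}=\frac12\partial_\zeta^2U_\ell(0,0)$. Its limit $j(\lambda)$ solves $\ddot j=12Uj$ with $j(0)=1$ and $\dot j(0)=0$. By (0.1), $j(\lambda)=J(s\lambda)$. ∎

### 2.3. The curve near the critical point

A *regular family* is either a single regular pair, or a sufficiently far tail of a sequence as in Lemma 2.2 with $s<s_c$. Below, the positive constants $K,\eta,\eta'$ depend only on the family, and $K$ may change from line to line.

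**Proposition 2.3.** *In a regular family the following hold.*

1. *We have $b=X(1,0)$, and $0\le b-b(\tau)\le K\varepsilon$ for $0\le\varepsilon\le\eta'L^{-2}$.*
2. *For $\tau\le\tau_c$, the series $V'$ converges on the disc $|x|<b+\eta L^{-2}$. On compact subsets of the annulus $b<|x|<b+\eta L^{-2}$, the derivatives $\partial_\tau W$ and $\partial_\tau V'$ stay bounded as $\tau\uparrow\tau_c$, and the limits $\delta W$ and $\delta V'$ exist uniformly. Moreover $\sum_k\delta q_k\,b^k\le KL^3$.*
3. *As $x\downarrow b$, we have $W(x)-W(b)=O(x-b)$ and*
$$\delta W(x)\sim\delta T_1\Big(\frac{J_r(p)}{b_c-a_c}\Big)^{1/2}(x-b)^{-3/2}.$$

*Proof.* Throughout the family, the $U_\ell$ and $P_\ell$ are bounded on a fixed neighbourhood of $0$, and the $J^{(\ell)}$ are bounded below. Cauchy's estimates give
$$\partial_\zeta U_\ell=2\zeta J^{(\ell)}+O(|\zeta|^2+|\hat\varepsilon|). \tag{2.4}$$
By Rouché's theorem we can choose $\zeta_0,\eta,\eta'$ so that the following holds for $|\hat\varepsilon|\le\eta'$. In the disc $|\zeta|<\zeta_0$, the function $X$ has exactly one critical point $\zeta_*(\hat\varepsilon)$, and its critical value is within $\eta h^2$ of $X(1,0)$. Each $x$ with $|x-X(1,0)|\le2\eta h^2$ has exactly two preimages $\zeta_\pm$ in that disc, counted with multiplicity.

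*Step 1: $(X,Y)$ is the combinatorial branch.* Fix a small $\zeta_1\in(0,\zeta_0)$ and decrease $\eta'$. For real $\zeta$ near $\zeta_1$ and $0\le\hat\varepsilon\le\eta'$, all $w_\ell$ are positive, and so are all $\partial_\zeta U_\ell$ by (2.4).

Then $A_\ell>0$. Also $B_\ell\in(0,1)$, because $B_\ell(1-B_\ell)=A_\ell+A_{\ell+1}$. Since $z>1$, the value $A_{L+1}$ is the sum of the series $T(1-B_L)$. So $\mathbf v=(A_\ell,B_\ell)_{\ell\le L}$ is a positive solution of (2.1), which we abbreviate to $\mathbf v=\Phi(\mathbf v,x)$.

The vector $\mathbf n=-\partial_\zeta\mathbf v$ is positive, because $B_\ell=1-x_\ell$ and $A_\ell=t/(x_\ell+x_{\ell-1}-1)$. Differentiating the system gives
$$\mathbf n=D\Phi\,\mathbf n-\partial_x\Phi\;\partial_\zeta X ,$$
where $D\Phi$ is the Jacobian matrix in $\mathbf v$. The vector $-\partial_x\Phi\,\partial_\zeta X$ is nonnegative and nonzero. The matrix $D\Phi$ is nonnegative and irreducible, so its spectral radius is less than $1$.

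Let $\mathbf v_0\le\mathbf v$ be the least solution. Since $\Phi$ has nonnegative coefficients, $\mathbf v-\mathbf v_0\le D\Phi(\mathbf v)(\mathbf v-\mathbf v_0)$. Hence $\mathbf v=\mathbf v_0$, and Lemma 2.1 gives $W(X)=Y$ near $\zeta_1$.

*Step 2: the endpoint of the cut.* The function $X$ is strictly increasing for $\zeta\in(\zeta_*,\zeta_1]$. So $W$ continues analytically along the real axis down to the critical value at $\zeta_*$. It is singular there. Otherwise $Y$ would take equal values at $\zeta_+$ and $\zeta_-$, although $z$ is a rational function of $(X,Y)$.

By Pringsheim's theorem and Proposition 1.1(2), this critical value is $b(\tau)$. After the rescaling (2.3) it is a bounded holomorphic function of $\hat\varepsilon$. This proves (1).

*Step 3: the potential.* For real $x$ slightly below $b(\tau)$, the boundary values $W(x\pm i0)$ are the values of $Y$ at $\zeta_\pm$. By Proposition 1.1(2) and (2.3),
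$$V'(x)=x-x^2+\frac{h^3}{12}\big(P_0(\zeta_+)+P_0(\zeta_-)\big). \tag{2.5}$$
The symmetric sum is holomorphic and bounded for $|x-b|<2\eta h^2$ and $|\varepsilon|<\eta'h^2$. The series $x-V'$ has nonnegative coefficients, so Pringsheim's theorem shows that it converges for $|x|<b+2\eta h^2$.

*Step 4: dependence on $\tau$.* Fix $x\ne b$ in this small disc around $b$. At $\varepsilon=0$, both $\zeta_\pm$ are simple roots, and $\xi$ is a local coordinate near each of them.

By §1.2, the two branches of $T(\xi)$ have no linear term in $\varepsilon$. The map $F=(F^1,F^2)$ depends only on $\varepsilon^2$. By the implicit function theorem, the two branches of $Y$ at fixed $x$ have no linear term either. Their coefficients of $\varepsilon^3$ are
$$\delta Y=\Big(\partial_TF^2-\frac{dY}{dx}\,\partial_TF^1\Big)\delta T=\det(DF)\,\delta T\,\frac{d\xi}{dx}=\delta T\,\frac{d\xi}{dx}. \tag{2.6}$$
At $\varepsilon=0$ and $z\to1$, we have $dx/d\xi\to J_r(p)$, $X-b\asymp(z-1)^2$ and $Y-Y(1,0)=O((z-1)^2)$. Together with (1.4) and (2.6), this proves (3).

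It also follows that (2.5) has no linear term in $\varepsilon$. Cauchy's estimate then gives $|\delta V'|\le Kh^3h^{-6}=KL^3$ for $|x-b|\le\eta h^2$.

The $\tau$-derivatives of $W$ and of $x-V'$ are series in $x^{\mp1}$ with nonnegative coefficients. So bounds at positive $x$ extend to circles. Vitali's theorem now gives (2). ∎

## 3. The percolation probability as a residue

In this section we fix a regular family. We write $\theta_r(p)$ as a contour integral around the boundary point, and move the contour to the critical points with the Virasoro constraints. All contours are circles in the annulus of Proposition 2.3(2).

### 3.1. At the boundary point

**Lemma 3.1.** *For each finite map $\mathfrak c$ of perimeter $1$,*
$$\delta T_1\;\mathbb P(C=\mathfrak c)=t^{|\mathfrak c|}\sum_f\delta q_{\deg f}\prod_{f'\ne f}q_{\deg f'} . \tag{3.1}$$
*Moreover,*
$$\delta T_1\;\theta_r(p)=\frac1{2\pi i}\oint\delta y\;\sigma\,dx . \tag{3.2}$$

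*Proof.* Give a triangulation of perimeter $1$ with $n$ vertices the weight $n(n-1)\tau^{n-2}$. The total weight is $\partial_\tau^2T_1$, which diverges as $\tau\uparrow\tau_c$. So $n\to\infty$ in probability, and the normalized measure converges locally to the UIPT.

The events $\{C\neq\varnothing\}$ and $\{C=\mathfrak c\}$ are determined by balls of bounded radius around the root. Hence $\mathbb P(C\ne\varnothing)=\delta W_1/\delta T_1$. Applying $\delta$ to the weight in Lemma 1.2 gives (3.1), because first derivatives in $\tau$ stay bounded.

Summing (3.1) over $\mathfrak c$ and using (1.2), we get
$$\delta T_1\;\mathbb P(0<|C|<\infty)=\sum_k\delta q_k\frac{\partial W_1}{\partial q_k}=\frac1{2\pi i}\oint\tfrac12\,\delta V'\,\sigma\,dx .$$
Since $W_0=t$, we have $\delta W=\delta W_1\,x^{-2}+O(x^{-3})$. Therefore $\delta W_1=\frac1{2\pi i}\oint\delta W\,\sigma\,dx$. Subtracting the two identities gives (3.2). ∎

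### 3.2. At the critical points

**Lemma 3.2.** *The function $M=-2y/\sigma$ extends holomorphically to the disc $|x|<b+\eta L^{-2}$. Its only zero with $|x|\le b$ is a simple zero at $b$. The function $M\,\delta y\,\sigma$ also extends holomorphically to this disc.*

*Proof.* Differentiate (1.1) in $t$ at fixed $q_k$, and use $\partial_tW=1/\sigma$. This shows that $M$ has no negative powers of $x$. Since $W/\sigma$ has only negative powers, $M$ is the nonnegative part of $V'/\sigma$. Explicitly,
$$M(x)=1-\sum_{j\ge0}m_jx^j,\qquad m_j=\sum_{\ell\ge0}q_{j+\ell+2}\,\partial_tW_\ell\ge0,\qquad m_1\ge q_3>0 .$$
By Proposition 2.3(3), the function $y=-M\sigma/2$ is Lipschitz as $x\downarrow b$. This forces $M(b)=0$, that is, $\sum m_jb^j=1$. Since $m_1>0$, the triangle inequality excludes any other zero with $|x|\le b$, and $M'(b)<0$.

Next differentiate (1.1) twice in $\tau$ and divide by $\kappa$. We have $\partial_\tau^2(y^2)=2y\,\partial_\tau^2y+2(\partial_\tau y)^2$, and $\partial_\tau y$ is bounded. In the limit we obtain the linearized constraints
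$$\oint x^{m+1}\,y\,\delta y\,dx=0,\qquad m\ge-1 .$$
Thus $-2y\,\delta y=M\,\delta y\,\sigma$ extends holomorphically to the disc. ∎

**Proposition 3.3.** *For a regular pair,*
$$\theta_r(p)=\frac1{\delta T_1}\operatorname*{Res}_{x=b}\,\delta y\,\sigma\,dx=\Big(J_r(p)\,\frac{b-a}{b_c-a_c}\Big)^{1/2}.$$

*Proof.* By Lemma 3.2, the integrand of (3.2) is meromorphic in the disc. In $|x|\le b$ it has at most one pole, which is simple and lies at $b$. The residue formula gives the first equality. Since $\delta V'$ is holomorphic at $b$, the residue equals $\lim_{x\downarrow b}(x-b)\,\delta W\,\sigma$. Proposition 2.3(3) evaluates this limit. ∎

### 3.3. Proof of Theorem 2

*The threshold.* At $p=0$ all $u_\ell(1)$, $w_\ell(1)$ and $J^{(\ell)}$ equal $1$, so the pair is regular. Regularity is an open condition in $p$. Let $p^*$ be the first value at which it fails. Since $J^{(L-1)}=1-2p$, we have $p^*\le1/2$.

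Take $p<p^*$ and evaluate at $z=1$. The relation $w_\ell+w_{\ell+1}=3-u_\ell^2$ gives $w_\ell<3$ and $|u_\ell|<\sqrt3$ for $1\le\ell\le L$. Also $u_0\le1$, because $W_\ell\le T_\ell$ implies $b\le b_c$. So $w_\ell=2(1-p)/(u_\ell+u_{\ell-1})$ is bounded below. It follows that at $p^*$ all $w_\ell$ are positive and all $J^{(\ell)}$ are finite and nonnegative.

At $p^*$, write $\dot w_\ell=\lim_{z\to1}dw_\ell/du_L$. For $1\le\ell\le L$, equation (0.2) gives
$$\dot w_\ell=-\frac{w_\ell^2\,\big(J^{(\ell)}+J^{(\ell-1)}\big)}{2(1-p^*)}\le0,\qquad \dot w_\ell+\dot w_{\ell+1}=-2u_\ell J^{(\ell)} .$$
Suppose $J^{(\ell)}=0$ for some $1\le\ell<L$. Then $\dot w_{\ell+1}=0$, and hence $J^{(\ell+1)}=0$. Repeating this contradicts $J^{(L)}=1$. So regularity fails because $J^{(0)}=0$, and $p^*=p_r$.

By Proposition 3.3, $\theta_r(p)>0$ for $p<p_r$. Since $b-a\le2b_c$, we also have $\theta_r(p)\to0$ as $p\uparrow p_r$. The function $\theta_r$ is nonincreasing, so it vanishes for $p\ge p_r$.

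*The formula.* We have $b_c-a_c=2/\sqrt3$ and $b=\frac12+u_+/(2\sqrt3)$. It remains to show that $a=\frac12+u_-/(2\sqrt3)$.

The coordinate $z$ is a rational function of $(x,W)$. It is therefore a meromorphic function of $x\in\mathbb P^1\setminus[a,b]$, real on the real axis, with $X(z(x),0)=x$. As $x$ runs from $b$ through $\infty$ to $a$, the point $z$ moves monotonically from $1$ in the increasing direction and meets no critical point of $X$.

Its limit is a critical point, since otherwise $W$ would be meromorphic at $a$. That is impossible, because $W=\frac12(V'-M\sigma)$ and $M(a)\ne0$.

*The limit $r\to\infty$.* Let $2L^4p\to s^4$ and apply Lemma 2.2. If $s<s_c$, the pair is eventually regular, so $\theta_r(p)>0$ and $p<p_r$. If $s$ is slightly larger than $s_c$, then $J_r(p)<0$ eventually, so $p\geq p_r$. Hence $r^4p_r\to s_c^4/2=\rho_c/3$. ∎

### 3.4. Finite clusters

To pass to the continuum, we need finite clusters to have size of order at most $L^4$.

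**Lemma 3.4.** *In a regular family, $\mathbb P(N\le|C|<\infty)\le KL^2N^{-1/2}$ for all $N\ge1$.*

*Proof.* Since $q_3\ge1$, the values $R$ and $S$ are at least the corresponding values for triangulations with vertex weight $t$:
$$R\ge R_\triangle(t),\qquad S\ge S_\triangle(t). \tag{3.3}$$
So $R$ and $S$ are bounded below. They are bounded above because $b\le b_c$.

Put $\pi_k=\delta q_k\,(\partial W_1/\partial q_k)/\delta T_1$, so that $\sum\pi_k=\mathbb P(0<|C|<\infty)\le1$. The coefficient in (1.2) is $b^kR^{-1/2}$ times the probability that a lazy simple random walk is at $1$ after $k$ steps. Hence $\partial W_1/\partial q_k\le Kb^kk^{-3/2}$. Splitting the sum at $k=L^2$ and using Proposition 2.3(2), we get
$$\sum_k(k+1)\pi_k\le L^2+1+\frac KL\sum_k\delta q_k\,b^k\le KL^2. \tag{3.4}$$

Let $\tau=(1-\varepsilon^2)\tau_c$ with $\varepsilon\le\eta'L^{-2}$, decreasing $\eta'$ if necessary. Both $S$ and $2\sqrt R$ increase with $\tau$, and their sum is $b(\tau)$. By Proposition 2.3(1), each is at least $1-K\varepsilon$ times its value at $\tau_c$.

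The right side of (1.2) is a homogeneous polynomial of degree $k+1$ in $S$ and $\sqrt R$, with nonnegative coefficients. From (3.1) and $q_k(\tau)\le q_k(\tau_c)$ we obtain
$$\mathbb E\big[(1-\varepsilon^2)^{|C|};\,0<|C|<\infty\big]\ \ge\ \sum_k\frac{\delta q_k}{\delta T_1}\,\frac{\partial W_1}{\partial q_k}\bigg|_{\tau}\ \ge\ \sum_k(1-K\varepsilon)^{k+1}\pi_k .$$
Together with (3.4), this gives
$$\mathbb E\big[1-(1-\varepsilon^2)^{|C|};\,|C|<\infty\big]\le K\varepsilon L^2 .$$
Take $\varepsilon=N^{-1/2}$. If this exceeds $\eta'L^{-2}$, the lemma holds trivially after enlarging $K$. ∎

## 4. Passage to the Brownian plane

In this section we recall three properties of the Brownian plane and deduce Theorem 1.

### 4.1. The Brownian plane

**(B1)** As $r\to\infty$, the UIPT with distances divided by $r$ and vertex mass $1/(3r^4)$ converges in law to $\mathcal P$ in the local Gromov–Hausdorff–Prokhorov topology [Bud18].

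**(B2)** The space $\mathcal P$ is geodesic, and its closed balls are compact. For $\gamma>0$, the space $(\mathcal P,\gamma D,\gamma^4\mu,o)$ has the same law as $(\mathcal P,D,\mu,o)$ [CLG14].

**(B3)** Almost surely,
$$c:=\inf\big\{\epsilon^{-9/2}\mu(B(x,\epsilon)):\ D(o,x)\le1,\ 0<\epsilon\le1\big\}>0 .$$
This is the standard volume lower bound coming from the Hölder continuity of the labels. See [Mie13] for the Brownian sphere, and [CLG14] for its local coupling with the plane.

**Lemma 4.1.** *Fix $\epsilon>0$. Almost surely, the $\epsilon$-neighbourhood of every unbounded connected set containing $o$ has infinite volume.*

*Proof.* For each $n$, the neighbourhood contains at least $n/(3\epsilon)$ disjoint balls of radius $\epsilon$ with centres within distance $n$ of $o$. By (B2) and (B3), for $n\ge\epsilon$ each such ball has volume at least $c_n\epsilon^{9/2}n^{-1/2}$, where $c_n$ has the law of $c$. The total is at least $c_n\epsilon^{7/2}n^{1/2}/3$, which tends to infinity in probability. ∎

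### 4.2. Proof of Theorem 1

Write $g(\rho)=\sqrt{J((2\rho/3)^{1/4})}$. Fix $0<\rho<\rho_c$, take $p=\rho/(3r^4)$, and denote the discrete cluster by $C_r$. By Lemma 2.2, these pairs form a regular family for large $r$, and $J_r(p)\to g(\rho)^2$.

By (2.3), $S+2\sqrt R=b\to b_c$. Since $t\to\tau_c$, the inequalities (3.3) force both $S$ and $R$ to converge to their critical values for triangulations. So $b-a\to b_c-a_c$, and Proposition 3.3 gives
$$\mathbb P(|C_r|=\infty)\longrightarrow g(\rho). \tag{4.1}$$

The intensity of the centres is $\rho$ times the rescaled counting measure. By (B1) and Poisson approximation, the rescaled triangulation and its centres converge jointly to $(\mathcal P,\Pi)$. By Skorokhod's theorem, we may assume that this convergence is almost sure, on bounded sets of a common metric space.

Let $\mathcal C_\gamma$ be the component of $o$ in the open set $\{D(\cdot,\Pi)>\gamma\}$, taken to be empty if $o$ is not in that set. By (B2) it is open and path connected, and
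$$\mathbb P(\mathcal C_\gamma\text{ is unbounded})=\theta(\rho\gamma^4).$$

*Lower bound.* Let $\gamma<1$, and suppose that $C_r$ is infinite for infinitely many $r$. Fix $n$. For each such $r$ there is a vacant path from the root to distance $nr$.

For large $r$, replace the vertices of this path by nearby points of $\mathcal P$, and join consecutive points by geodesics. The resulting path stays at distance $1-o(1)>\gamma$ from $\Pi$. As $n$ is arbitrary, $\mathcal C_\gamma$ is unbounded. By (4.1) and Fatou's lemma,
$$\theta(\rho\gamma^4)\ge g(\rho)\qquad(\gamma<1). \tag{4.2}$$

*Upper bound.* Let $1<\gamma'<\gamma$, and suppose that $\mathcal C_\gamma$ is unbounded. Then $\mathcal C_{\gamma'}$ contains its open $(\gamma-\gamma')$-neighbourhood. By Lemma 4.1, $\mu(\mathcal C_{\gamma'})=\infty$ almost surely on this event.

Approximate paths in $\mathcal C_{\gamma'}$ by concatenations of short graph geodesics. For any compact subset of $\mathcal C_{\gamma'}$, this shows that the vertices in a small fixed neighbourhood of it belong to $C_r$ for all large $r$. Hence $|C_r|/r^4\to\infty$ on this event.

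For every $n$, Fatou's lemma, (4.1) and Lemma 3.4 now give
$$\theta(\rho\gamma^4)\le\liminf_{r\to\infty}\mathbb P(|C_r|\ge nr^4)\le g(\rho)+Kn^{-1/2}.$$
Letting $n\to\infty$, we get
$$\theta(\rho\gamma^4)\le g(\rho)\qquad(\gamma>1). \tag{4.3}$$

*Conclusion.* Since $g$ is continuous, (4.2) and (4.3) give $\theta=g$ on $(0,\rho_c)$. The case $\rho=0$ is trivial. The function $\theta$ is nonincreasing and $g(\rho)\to0$ as $\rho\uparrow\rho_c$, so $\theta(\rho)=0$ for $\rho\ge\rho_c$.

Finally, suppose that with positive probability an unbounded vacant component meets $B(o,n)$. Delete the points of $\Pi$ in $B(o,n+2)$, which connects $o$ to that component. The modified configuration has a law absolutely continuous with respect to the original one, so $\theta(\rho)>0$. This cannot happen for $\rho\ge\rho_c$. ∎

## 5. Examples

In this section we make Theorem 2 explicit for the two smallest radii, and compare both theorems with known results. Put $c=1-2p$.

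### 5.1. Radius zero

This is site percolation, with vacant sites of density $1-p$. Writing $z=1+v$, the recursion (0.2) gives
$$u_0=\frac{c+v}{1-v^2}-v,\qquad J_0(p)=c .$$
Hence $p_0=1/2$, which is Angel's threshold.

The critical points with $v\neq0$ solve $v^3-3v=2c$. The positive one is $v=2\cos(\frac13\arccos c)$, and it gives $u_+-u_-=v^3/2$. Therefore
$$\theta_0(p)=\sqrt{1-2p}\;\cos^{3/2}\!\Big(\tfrac13\arccos(1-2p)\Big),\qquad p<\tfrac12 .$$
Up to the convention at the root, this is the case solved in [Men23].

### 5.2. Radius one

Two steps of (0.2) give
$$J_1(p)=\frac{(1+c)(2c^2-1)}{(2-c^2)^2}-c .$$
So $1-2p_1$ is the root in $(0,1)$ of
$$c^5-6c^3-2c^2+5c+1=0,$$
and $p_1\approx0.0452$. The value $L^4p_1\approx0.72$ is already close to the limit $\rho_c/3\approx0.704$.

### 5.3. Small intensity

Equation (0.1) gives $J(s)=1-s^4+O(s^8)$, so $\theta(\rho)=1-\rho/3+O(\rho^2)$.

To first order, one expects the root to be cut off from infinity by a single ball. The coefficient of $-\rho$ should then be the mean volume of a unit ball together with the bounded components of its complement. The Laplace transform of this volume is computed in [CLG16], and it gives the mean $1/3$, in agreement with Theorem 1.
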